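# The degrees of holomorphic differential forms on $A_g$.

Claude

*Autonomous unpublished manuscript*

Let $A_g$ be the moduli space of principally polarized complex abelian varieties of dimension $g\ge3$, and let $N=g(g+1)/2$ be its dimension. Weissauer [W] proved in 1983 that a smooth projective model of $A_g$ can carry a nonzero holomorphic form of degree $p>0$ only if
$$p=p(a):=a(2g+1-a)/2\qquad(1\le a\le g).$$
Which of these degrees occur has been known only in special cases. For $2a<g$ the forms are singular modular forms and are described by theta series. The problem in the remaining range is listed as open in [Y, §9]. Freitag found forms of degree $N$ when $24$ divides $g$ [F1], and forms of degree $N-1$ when $g\equiv1\bmod8$, $g\ge17$ [F2]. Salvati Manni [SM] extended the second result to $g\equiv1\bmod4$, $g\ne5,13$. Small values of $g$ can be treated with the tables in [CR], [CL] and [T]. Recently Canning, Petersen and Taïbi [CPT] settled the degrees $p\le23$ for all $g$, and Horinaga and Ma [HM] constructed holomorphic forms on some orthogonal modular varieties.

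We solve the problem for all $g\ge20$ and all degrees. Define $r=r(g,a)$ by the following table.

| $a\bmod 4$ | 0 | 1 | 2 | 3 |
|---|---|---|---|---|
| $g$ odd | 0 | 1 | 1 | 2 |
| $g$ even | 0 | 3 | 2 | 1 |

We show that *for $g\ge20$ there is a nonzero holomorphic form of degree $p(a)$ if and only if*
$$a\ge r\,(2g-2a+1).\tag{$*$}$$
The condition is necessary for every $g$, and for $g=19$ it is not sufficient. We also show that the geometric genus of $A_g$ is positive for all $g\ge11$, except possibly $g=14$.

The proof uses Arthur's multiplicity formula [A], in the explicit form for level one developed by Chenevier, Lannes, Renard and Taïbi. Like [CPT], it therefore inherits the dependence of [A] on the weighted fundamental lemma. The introduction of [CPT] describes the status of that lemma.

## Holomorphic forms and Arthur parameters.

We write $\Gamma_g=\mathrm{Sp}(2g,\mathbf Z)$ and $G=\mathrm{Sp}(2g,\mathbf R)$. Let $h(g,a)$ be the dimension of the space of holomorphic forms of degree $p(a)$ on a smooth projective model of $A_g$. Throughout we put
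$$\alpha=g-a,\qquad d=2\alpha+1,$$
so that $(*)$ reads $a\ge rd$. Note that $d\equiv1\bmod4$ if $g$ and $a$ have the same parity, and $d\equiv3\bmod4$ otherwise. By $[x,y]$ we mean an interval of integers.

A *cuspidal representation* will always be a self-dual cuspidal automorphic representation of some $\mathrm{GL}(n)$ over $\mathbf Q$ which is unramified at all primes. It is either orthogonal or symplectic. Its *weights* are the $n$ eigenvalues of its infinitesimal character. They are symmetric about $0$.

Let $X=\{x_1>\dots>x_g\}$ be a set of positive integers. A *parameter* for $X$ is an unordered formal sum
$$\psi=\pi_0[d_0]\oplus\pi_1[d_1]\oplus\dots\oplus\pi_s[d_s]$$
with the following properties.

1. Each $d_i$ is a positive integer, and $\pi_i$ is a cuspidal representation of $\mathrm{GL}(n_i)$. It is orthogonal if $d_i$ is odd and symplectic if $d_i$ is even.
2. As $i$ varies and $c$ runs over the weights of $\pi_i$, counted with multiplicity, the sets
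$$\Bigl\{c-\tfrac{d_i-1}2,\ c-\tfrac{d_i-3}2,\ \dots,\ c+\tfrac{d_i-1}2\Bigr\}$$
form a partition of $X\cup\{0\}\cup(-X)$.

We call these sets *blocks*. The block containing $0$ has centre $0$, and we number the summands so that it belongs to $\pi_0$. Then $n_0$ and $d_0$ are odd, and the other $n_i$ are even. For $i\ge1$ let $X_i$ be the union of the positive blocks of $\pi_i$, and put $b_i=\#X_i=n_id_i/2$. We define two signs
$$\chi_i=(-1)^{\#\{\nu\ \mathrm{odd}\,:\ x_\nu\in X_i\}},\qquad
\epsilon_i=\prod_{j\ne i}\epsilon(\pi_i\times\pi_j)^{\min(d_i,d_j)}.$$
Here $\epsilon(\pi_i\times\pi_j)$ is the Rankin–Selberg root number, and $j=0$ is included in the product. We call $\psi$ *admissible* if $\chi_i=\epsilon_i$ for all $i\ge1$.

We need three known results. For their formulation in level one see [CR], [CL, chapter 8] and [T, §4].

**(A)** Each parameter $\psi$ has a packet of unitary representations of $G$. Each member of the packet has a character of the group generated by $s_1,\dots,s_s$, where $s_i\in\mathrm{SO}(2g+1,\mathbf C)$ is $-1$ on the $i$-th summand and $1$ on the others. Let $\sigma$ be an irreducible unitary representation with infinitesimal character $X$. Its multiplicity in the discrete spectrum of $L^2(\Gamma_g\backslash G)$ is the number of parameters for $X$ whose packet contains $\sigma$ with the character $s_i\mapsto\epsilon_i$ [A, Theorem 1.5.2].

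**(B)** The packets are those of Adams and Johnson [AJ], by [AMR]. Their members are the modules $A_{\mathfrak q}(\lambda)$ of [VZ] with Levi subgroup
$$\mathrm{Sp}(d_0-1,\mathbf R)\times\prod_B\mathrm U(p_B,q_B).$$
Here $B$ runs over the positive blocks, and there is one member for each choice of decompositions $\#B=p_B+q_B$. The character of a member is the restriction of the character of the discrete series attached to a $\theta$-stable Borel subalgebra of $\mathfrak q$ ([CR, appendix A], [T, §4.2.2]). If all $q_B$ are $0$, one can take the holomorphic discrete series, and the character is $s_i\mapsto\chi_i$ [CL, §8.5].

**(C)** If $\pi$ and $\pi'$ are both orthogonal or both symplectic, then $\epsilon(\pi\times\pi')=1$ [A, Theorem 1.5.3].

The other normalization of the characters in (B) replaces odd $\nu$ by even $\nu$. This makes no difference, since we shall see that $b_i$ is even.

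**Lemma 1.** *The number $h(g,a)$ is the number of admissible parameters for $X=[1,g]$ with $d_0=d$.*

*Proof.* The holomorphic $p$-forms on a smooth projective model are exactly the $\Gamma_g$-invariant holomorphic $p$-forms on the Siegel half space which are square integrable modulo $\Gamma_g$. For $p=N$ this is the usual criterion for extending a form of top degree. For $p<N$ every invariant form $\omega$ extends [FP], and it also extends to a smooth toroidal compactification of a neat cover. The invariant Kähler form $\kappa$ has Poincaré growth there [M]. Hence $\omega\wedge\bar\omega\wedge\kappa^{N-p}$ is integrable, which means that $\omega$ is square integrable.

By [W] the invariant forms of degree $p(a)$ are the vector valued modular forms of highest weight
$$(g+1,\dots,g+1,a,\dots,a),$$
with $a$ entries equal to $g+1$. So $h(g,a)$ is the multiplicity in the discrete spectrum of the unitary lowest weight module $\sigma_a$ with this lowest $K$-type.

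Write the roots of $\mathfrak p^+$ as $u_i+u_j$, $i\le j$. The weight above is the sum of those with $i\le a$. Thus $\sigma_a$ is the module $A_{\mathfrak q}(0)$ for which these are the noncompact roots in the nilradical of $\mathfrak q$. Its infinitesimal character is $[1,g]$.

Two modules $A_{\mathfrak q}(0)$ are isomorphic exactly when the noncompact roots in the nilradicals agree [VZ]. If some $q_B$ in (B) is positive, the nilradical contains a root $-2u_i$. If all $q_B$ vanish, its noncompact roots are the $u_i+u_j$ with $i\le j$ and $i\le g-(d_0-1)/2$. So $\sigma_a$ lies in the packet of $\psi$ if and only if $d_0=d$, and then its character is $s_i\mapsto\chi_i$. The lemma now follows from (A). $\square$

## The sign conditions.

As there is no ramification, all root numbers are archimedean. A pair of weights $\pm c$, $c>0$, corresponds to a two dimensional representation $I_c$ of the Weil group of $\mathbf R$. We have
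$$\det I_c=\mathrm{sgn}^{2c+1},\qquad \epsilon(I_c)=\mathrm i^{2c+1},\qquad I_c\otimes\mathrm{sgn}\cong I_c,$$
and $I_c\otimes I_{c'}=I_{c+c'}\oplus I_{|c-c'|}$ for $c\ne c'$. In particular, for $c\in\frac12+\mathbf Z$ and $c'\in\mathbf Z$,
$$\epsilon(I_c)=(-1)^{c+1/2},\qquad
\epsilon(I_c\otimes I_{c'})=\begin{cases}+1&\text{if }c'<c,\\-1&\text{if }c'>c.\end{cases}\tag{1}$$

**Lemma 2.** *Every $b_i$ is even. If $x_1,\dots,x_g$ alternate in parity, then $\chi_i=(-1)^{b_i/2}$.*

*Proof.* We first show that $b_i$ is even and that the sum of the elements of $X_i$ is congruent to $b_i/2$ mod $2$. If $d_i$ is even this is clear, because half of the elements of each block are odd.

If $d_i$ is odd, the positive weights $c$ of $\pi_i$ are integers, and we argue as in [CR]. The central character of $\pi_i$ is quadratic and unramified at all primes, so it is trivial. Hence the number $n_i/2$ of positive weights is even, and so is $b_i$. By (C), applied with the trivial representation of $\mathrm{GL}(1)$,
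$$1=\epsilon(\pi_i)=(-1)^{n_i/4+\sum c}.$$
The sum of the elements of $X_i$ is $d_i\sum c$, which is therefore congruent to $d_in_i/4=b_i/2$.

Suppose that the $x_\nu$ alternate in parity. Then $\chi_i$ counts either the odd or the even elements of $X_i$. As $b_i$ is even, both numbers are congruent to the sum of the elements. $\square$

For the rest of this section and in the next one, $X=[1,g]$ and $d_0=d$.

**Lemma 3.** *Suppose that $d_i$ is even.*

1. *If all odd $d_j$ ($j\ge0$) are greater than $d_i$, then $\chi_i=\epsilon_i$ if and only if $8$ divides $n_id_i$.*
2. *If all odd $d_j$ ($j\ge0$) are less than $d_i$, then $\chi_i=\epsilon_i$ if and only if $(g+1)n_i/2$ is even.*

*Proof.* By (C) only the $j$ with odd $d_j$ contribute to $\epsilon_i$. In the first case all their exponents are even. So $\epsilon_i=1$, and the assertion follows from lemma 2.

In the second case all their exponents are odd. The weight $0$ occurs exactly once, so (1) gives
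$$\epsilon_i=\prod_c(-1)^{c+1/2+M(c)}.$$
Here $c$ runs over the positive weights of $\pi_i$, and $M(c)$ is the number of blocks of odd length with centre greater than $c$. The blocks with centre greater than $c$ partition the interval $[c+(d_i+1)/2,\,g]$. Hence
$$M(c)\equiv g-c-(d_i-1)/2\pmod2,$$
and each of the $n_i/2$ factors of $\epsilon_i$ equals $(-1)^{g+1-d_i/2}$. By lemma 2 we obtain $\epsilon_i=(-1)^{(g+1)n_i/2}\chi_i$. $\square$

The positions of the blocks have disappeared from these conditions. All our constructions will use the following consequence.

**Corollary.** *Suppose that $d_1,\dots,d_s$ are even. Then $\psi$ is admissible if every summand with $i\ge1$ is of one of the following kinds.*

- (I) $n_i=4$.
- (II) $n_i=2$, $d_i<d$, *and $4$ divides $d_i$.*
- (III) $n_i=2$, $d_i>d$, *and $g$ is odd.*

## A vanishing theorem.

Write $n_0=2m+1$ and $b=b_1+\dots+b_s$. The positive blocks partition $[\alpha+1,g]$, so
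$$a=md+b.$$
Since $b$ is even, $m$ has the same parity as $a$.

**Lemma 4.** *Let $\psi$ be admissible, with $b\equiv2\bmod4$. Then $b>d$. If $g$ is even, then $b\ge2d$.*

*Proof.* Multiply the equations $\chi_i=\epsilon_i$ for $i\ge1$. Each root number which does not involve $\pi_0$ occurs twice, so
$$-1=(-1)^{b/2}=\prod_{i\ge1}\epsilon(\pi_0\times\pi_i)^{\min(d,d_i)}.$$
A factor on the right is $1$ if $d_i$ is odd, by (C). It is also $1$ if $d_i$ is even and less than $d$. So some $d_i$ is even and greater than $d$, and $b\ge b_i\ge d_i>d$.

Suppose that $b<2d$. Then $n_i=2$, and for $j\ne0,i$ we have
$$d_j\le b_j\le b-d_i<d<d_i.$$
The second part of lemma 3 applies and shows that $g$ is odd. $\square$

**Theorem 5.** *Let $g\ge3$. If $h(g,a)\ne0$, then $a\ge rd$.*

*Proof.* By lemma 1 there is an admissible parameter with $d_0=d$. If $m\ge r$, then $a\ge md\ge rd$. As $m\equiv a\bmod2$, the cases with $m<r$ are the following.

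| $g$ | $a\bmod4$ | $d\bmod 4$ | $r$ | $m$ |
|---|---|---|---|---|
| odd | 2 | 3 | 1 | 0 |
| odd | 3 | 1 | 2 | 1 |
| even | 2 | 1 | 2 | 0 |
| even | 1 | 3 | 3 | 1 |

In each row $b=a-md\equiv2\bmod4$. Lemma 4 gives $a>(m+1)d=rd$ in the first two rows, and $a\ge(m+2)d=rd$ in the last two. $\square$

## Some cusp forms of degree at most three.

To prove the converse we need a supply of cuspidal representations.

Let $w\ge11$ be odd, $w\ne13$. There is an elliptic eigen cusp form of weight $w+1$ and level one. It gives a symplectic cuspidal representation $\Delta_w$ of $\mathrm{GL}(2)$ with positive weight $w/2$. The symmetric powers $\mathrm{Sym}^2\Delta_w$ and $\mathrm{Sym}^6\Delta_w$ are orthogonal cuspidal representations ([GJ], [NT]). Their positive weights are $w$, respectively $3w,2w,w$.

Let $S_{j,k}$ be the space of cusp forms for $\Gamma_2$ of type $\mathrm{Sym}^j\otimes\det^k$, that is, of highest weight $(j+k,k)$. Suppose that $j>0$, $k\ge3$ and $S_{j,k}\ne0$. Then the spin and standard transfers of an eigenform are cuspidal ([CR, chapter 4], [CL, §9.1]). They give

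- a symplectic representation $P_{j,k}$ of $\mathrm{GL}(4)$ with positive weights $(j+2k-3)/2$ and $(j+1)/2$,
- an orthogonal representation $Q_{j,k}$ of $\mathrm{GL}(5)$ with positive weights $j+k-1$ and $k-2$.

We use the following entries of the published dimension tables ([CR], [T]; in degree two they go back to Tsushima's formula [Ts]).

**(D)** The space $S_{j,k}$ is nonzero for
$$(j,k)=(6,8),\ (8,9),\ (8,10),\ (8,11),\ (12,6),\ (24,4).$$
There is a nonzero cusp form for $\Gamma_3$ of highest weight $(14,12,6)$. In [CR] it corresponds to the Hodge weights $26,20,6$.

All other Siegel cusp forms that we need come from these by a Rankin–Cohen bracket. Such operators are well known (see for instance [Ib]). We include a proof because we need the bracket to be nonzero.

**Lemma 6.** *Let $n\ge2$. Let $F\ne0$ be a cusp form for $\Gamma_n$ of highest weight $(k_1,\dots,k_n)$, and let $E$ be a scalar modular form for $\Gamma_n$ of weight $l>0$ with constant term $1$. For every integer $t\ge0$ there is a nonzero cusp form for $\Gamma_n$ of highest weight*
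$$(k_1+l+2t,\ k_2+l,\ \dots,\ k_n+l).$$

*Proof.* Modular forms of a given highest weight correspond to $K$-finite functions on $\Gamma_n\backslash\mathrm{Sp}(2n,\mathbf R)$ which have this weight under the compact torus and are killed by $\mathfrak p^-$ and by the positive compact root vectors. These root vectors span the nilradical of a Borel subalgebra with simple roots
$$-2u_1,\quad u_1-u_2,\quad\dots,\quad u_{n-1}-u_n.$$
Let $\phi$ and $\eta$ correspond to $F$ and $E$, and let $D$ be a root vector for $2u_1$. Put
$$\xi=\sum_{\nu=0}^t(-1)^\nu\binom{k_1+t-1}{t-\nu}\binom{l+t-1}{\nu}\,D^\nu\phi\cdot D^{t-\nu}\eta .$$
This is the classical Rankin–Cohen bracket for the subgroup $\mathrm{SL}(2,\mathbf R)$ with roots $\pm2u_1$. So it is killed by the root vector for $-2u_1$. The other simple root vectors commute with $D$ and kill $\phi$ and $\eta$, so they kill $\xi$. Thus $\xi$ defines a modular form of the required weight. The derivatives of $\phi$ decrease rapidly and those of $\eta$ have moderate growth, so it is a cusp form.

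It remains to show that $\xi\ne0$. By density there is a $\gamma\in\mathrm{Sp}(2n,\mathbf Q)$ with $\phi(\gamma)\ne0$. The constant term of $E|\gamma$ is nonzero, because $\gamma$ is the product of an element of $\Gamma_n$ and an element of the Siegel parabolic subgroup. So $\Phi(E|\gamma)\ne0$, where $\Phi$ is the Siegel operator. Choose $\delta\in\mathrm{Sp}(2n-2,\mathbf R)$ near the identity such that $\phi(\gamma\delta)\ne0$ and $\Phi(E|\gamma)$ does not vanish at $\delta(\mathrm i1_{n-1})$.

On the coset $\gamma\delta\,\mathrm{SL}(2,\mathbf R)$ the functions $\phi$ and $\eta$ are lifts of elliptic modular forms for a congruence subgroup. Their expansions are $c_1q^\mu+\cdots$ and $c_2+\cdots$, with $\mu>0$ and $c_1c_2\ne0$. The restriction of $\xi$ is the lift of their bracket. Only the term $\nu=t$ contributes to the coefficient of $q^\mu$ in this bracket, and its contribution is a nonzero multiple of $\mu^tc_1c_2$. $\square$

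**Lemma 7.** *Let $j$ be even. Then $S_{j,k}\ne0$ in each of the following cases.*

1. *$k\ge12$ is even and $j\ge6$.*
2. *$k\ge10$ is even and $j\ge12$.*
3. *$k\ge8$ is even and $j\ge24$.*
4. *$(j,k)=(w-1,w+2)$ with $w\ge9$ odd.*

*Proof.* Products of the Eisenstein series of degree two and weights $4$ and $6$ give a form $E$ of every even weight $l\ge4$. By lemma 6, $S_{j,k}\ne0$ implies $S_{j+2t,k+l}\ne0$. Starting from $(6,8)$, $(12,6)$ and $(24,4)$ we obtain the first three cases. Starting from $(8,9)$ we obtain the last case for $w\ge11$. The case $w=9$ is contained in (D). $\square$

**Lemma 8.** *For each positive $d\equiv3\bmod4$ there is an orthogonal cuspidal representation $R_d$ of $\mathrm{GL}(7)$ whose positive weights are $13,10,3$ if $d=3$, and $3d,2d,d$ if $d\ge7$.*

*Proof.* For $d\ge11$ take $\mathrm{Sym}^6\Delta_d$.

By (D) there is a cusp form of degree three and weight $(14,12,6)$. Apply lemma 6 to it, with $t=2$ and with the theta series of $E_8$. This gives a cusp form of weight $(22,16,10)$. The corresponding holomorphic discrete series have infinitesimal characters
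$$X=\{k_1-1,k_2-2,k_3-3\}=\{13,10,3\}\quad\text{and}\quad\{21,14,7\}.$$
By (A) and (B), each of these two sets has an admissible parameter.

Neither set $X\cup\{0\}$ contains two consecutive integers, so all $d_i$ are $1$. Then (C) gives $\epsilon_i=1$. The elements of $X$ alternate in parity, so lemma 2 shows that $4$ divides every $b_i$. As $\#X=3$, there is no summand with $i\ge1$. The parameter is therefore a single cuspidal representation of $\mathrm{GL}(7)$. $\square$

## Construction of the holomorphic forms.

We now write down an admissible parameter with $d_0=d$ whenever $g\ge20$ and $a\ge rd$. The central block is always $[-\alpha,\alpha]$. In each case we check three things: the representations exist, the positive blocks partition $[\alpha+1,g]$, and the summands with $i\ge1$ are of the kinds (I), (II), (III). A summand $\pi[0]$ is to be omitted, and $\mathbf 1$ is the trivial representation of $\mathrm{GL}(1)$.

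**Lemma 9.** *If $g\ge21$ is odd and $a\ge rd$, then $h(g,a)\ne0$.*

*Proof.* For even $a$ take
$$\mathbf 1[d]\oplus\Delta_{2g+1-a}[a].\tag{2}$$
The index $2g+1-a$ is odd and greater than $g$, and the only positive block is $[\alpha+1,g]$. If $a>d$, the second summand is of kind (III). If $a<d$, then $r=0$, so $4$ divides $a$ and the summand is of kind (II).

For odd $a$ we have $a\ge d$. Hence $3a\ge2g+1$ and $a\ge15$. Take
$$\mathrm{Sym}^2\Delta_a[d]\oplus\Delta_a[a-d].\tag{3}$$
The positive blocks are $[a-\alpha,g]$ and $[\alpha+1,a-\alpha-1]$. If $a>2d$, the second summand is of kind (III). If $a<2d$, then $r=1$, so $a\equiv d\equiv1\bmod4$. The second summand is then absent or of kind (II). $\square$

For $a=g$ the parameter (3) is that of a lift of Miyawaki's type [Ik]. The existence of such lifts has been deduced from the multiplicity formula before; see [At].

**Lemma 10.** *If $g\ge20$ is even and $a\ge rd$, then $h(g,a)\ne0$.*

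*Proof.* We treat the four values of $r$ in turn.

*The case $r=0$.* Here $4$ divides $a$. If $a<d$ we use (2), whose second summand is of kind (II).

If $a>d$, then $3a>2g+1$, so $a\ge16$. Put $e=a/2$, which is even, and take
$$\mathbf 1[d]\oplus P_{2\alpha+e,\,e+2}[e].\tag{4}$$
The positive blocks are $[\alpha+1,\alpha+e]$ and $[\alpha+e+1,g]$, and the second summand is of kind (I). For $e\ge10$ it exists by case 1 of lemma 7. For $e=8$ we have $\alpha\ge4$, and it exists by case 2.

*The case $r=1$.* Here $a\equiv d\equiv3\bmod4$. Put $w=(a+d)/2$. Then $w$ is odd and $w\ge d$. Also $2w=2g+1-a\ge22$. If $w\ne13$, take
$$\mathrm{Sym}^2\Delta_w[d]\oplus P_{w-1,\,w+2}[w-d].$$
The second summand exists by case 4 of lemma 7 and is of kind (I). The positive blocks have centres $w/2$, $w$ and $3w/2$. They are
$$[\alpha+1,w-\alpha-1],\qquad[w-\alpha,w+\alpha],\qquad[w+\alpha+1,2w-\alpha-1],\tag{5}$$
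and $2w-\alpha-1=g$.

If $w=13$, then $a=2g-25$, so $g\le24$. For these three pairs we use the following parameters.

| $(g,a)$ | parameter | positive blocks |
|---|---|---|
| $(20,15)$ | $\mathrm{Sym}^2\Delta_{11}[11]\oplus\Delta_{37}[4]$ | $[6,16]$; $[17,20]$ |
| $(22,19)$ | $\mathrm{Sym}^2\Delta_{11}[7]\oplus\Delta_{11}[4]\oplus\Delta_{33}[4]\oplus\Delta_{41}[4]$ | $[8,14]$; $[4,7]$; $[15,18]$; $[19,22]$ |
| $(24,23)$ | $\mathrm{Sym}^2\Delta_{23}[3]\oplus P_{12,12}[10]$ | $[22,24]$; $[2,11]$, $[12,21]$ |

The summands after the first are of kind (II) in the first two rows and of kind (I) in the last.

*The case $r=2$.* Here $w=a/2$ is odd and $w\ge d$. From $5a\ge4g+2$ we obtain $w\ge9$. By case 4 of lemma 7 we can take
$$Q_{w-1,\,w+2}[d]\oplus P_{w-1,\,w+2}[w-d].\tag{6}$$
The positive blocks are those in (5) together with $[2w-\alpha,2w+\alpha]$, and now $2w+\alpha=g$. The second summand is of kind (I).

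*The case $r=3$.* Here $a\equiv1$ and $d\equiv3\bmod4$. Suppose first that $d\ge7$. The positive blocks of $R_d[d]$ partition $[\alpha+1,\alpha+3d]$. The remaining interval $[\alpha+3d+1,g]$ has length $a-3d$, which is divisible by $4$. Cut it into intervals $[x+1,x+4]$, and add the summand $\Delta_{2x+5}[4]$ for each of them. These summands exist because $x\ge24$, and they are of kind (II).

Now suppose that $d=3$. Then $g\equiv2\bmod4$ and $g\ge22$, so $e=(g-18)/2$ is even and positive. Take
$$R_3[3]\oplus P_{12,\,12+e}[4]\oplus P_{28+e,\,6+e}[e].$$
The last two summands exist by cases 1 and 3 of lemma 7, and they are of kind (I). The positive blocks of the three summands are
$$[2,4],\ [9,11],\ [12,14];\qquad[5,8],\ [15+e,18+e];\qquad[15,14+e],\ [19+e,18+2e].$$
They partition $[2,g]$. $\square$

**Theorem 11.** *Let $g\ge20$ and $p>0$. A smooth projective model of $A_g$ carries a nonzero holomorphic $p$-form if and only if $p=a(2g+1-a)/2$ for an integer $a$ with*
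$$1\le a\le g,\qquad a\ge r(g,a)\,(2g-2a+1).$$
*This statement is false for $g=19$.*

*Proof.* The first assertion follows from Weissauer's theorem, theorem 5, and lemmas 9 and 10.

For $g=19$ and $a=13$ we have $d=13$ and $r=1$, so the inequality holds. In any parameter with $d_0=13$, the number $m$ is odd and $13=13m+b$. So $m=1$ and $b=0$, and $\pi_0$ is a cuspidal representation of $\mathrm{GL}(3)$ with positive weight $13$. By (A) and (B) in degree one, it would give a nonzero elliptic cusp form of weight $14$ and level one. There is no such form, so $h(19,13)=0$. $\square$

**Corollary.** *For every $g\ge20$ there are nonzero holomorphic forms of degrees $N$ and $N-1$, and the least positive degree of a nonzero holomorphic form is $4g-6$. The number of degrees which occur is $\frac7{15}g+O(1)$ for odd $g$ and $\frac{44}{105}g+O(1)$ for even $g$.*

*Proof.* The inequality $(*)$ holds for $a=g$, $g-1$ and $4$, and it fails for $a=1,2,3$. It is equivalent to $a\ge r(2g+1)/(2r+1)$. So each residue class mod $4$ contributes $g/(8r+4)+O(1)$ values of $a$. $\square$

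## The geometric genus.

For forms of top degree the constructions also cover almost all small $g$.

**Theorem 12.** *The geometric genus of $A_g$ is positive for every $g\ge11$ with $g\ne14$.*

*Proof.* We have $a=g$ and $d=1$, and by theorem 11 we may assume that $g\le19$. For $g=11,15,17,19$ use (3). For $g=13$ use
$$\mathrm{Sym}^2\Delta_{11}[1]\oplus\Delta_{11}[10]\oplus\Delta_{25}[2].$$
Its positive blocks are $\{11\}$, $[1,10]$ and $[12,13]$, and its last two summands are of kind (III).

For $g=12$ and $g=16$ use (4), which needs $S_{6,8}\ne0$ and $S_{8,10}\ne0$. For $g=18$ use (6), which needs $S_{8,11}\ne0$. All three spaces are nonzero by (D). $\square$

For $g\le10$ the geometric genus is zero, since there is no cusp form of degree $g$ and weight $g+1$ [CL, §9.5].

## Open problems.

1. Is the geometric genus of $A_{14}$ positive? Equivalently, is there a cusp form of degree $14$ and weight $15$? The parameter (6) is not available, because $S_{6,9}=0$.

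2. Can the forms of lemma 10 with $r>0$ be given by explicit Fourier expansions? Is there a proof of theorem 5 which avoids the multiplicity formula, and which explains the thresholds $a/g=2/3$, $4/5$ and $6/7$ geometrically?

3. How does $h(g,a)$ grow when $g$ tends to infinity and $a/g$ tends to a limit?
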